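# Tight Bounds for Two-Variable and Linear Temporal Logic on Recursive Markov Chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benedikt, Lenhardt and Worrell compared the cost of verifying linear temporal logic (LTL), two-variable logic ($\mathrm{FO}^2$) and their fragments. For recursive Markov chains they obtained PSPACE and EXPSPACE upper bounds, none known to be tight. We replace these by matching upper and lower bounds. The probability of an LTL formula can be computed to exponentially many significant bits in exponential time, while comparing it exactly with a threshold is $\mathrm{EXP}^{\mathrm{PosSLP}}$-complete. Computing the probability to a prescribed accuracy is #EXP-complete for $\mathrm{FO}^2$. For the stutter-free fragments it is equivalent to #P together with PosSLP, and to #P alone on hierarchical chains.

The main tool is an iteration that solves monotone polynomial systems in a number of arithmetic operations that is polynomial in the dimension and doubly logarithmic in the accuracy and conditioning. It shows in particular that the termination problem for arbitrary recursive Markov chains is equivalent to PosSLP.

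## 1. Introduction

Verifying a recursive probabilistic program is hard for two reasons. One is the specification, which may describe a very large automaton. The other is arithmetic. A procedure that either returns or calls itself twice, with equal probability, terminates with probability equal to the least solution of
$$x=\tfrac12+\tfrac12x^2 .$$
Newton's method gains only one bit per iteration on this equation. When $n$ such equations are nested, it can need exponentially many iterations to gain the first bit [EKL10].

Benedikt, Lenhardt and Worrell [BLW13] used automata to analyse LTL, unary temporal logic UTL, $\mathrm{FO}^2$, the stutter-free fragments TL and $\mathrm{FO}^2[<]$, and the combination $\mathrm{FO}^2[\mathrm{LTL}]$. Their tables leave a gap for each of these logics on recursive Markov chains (RMCs), where the upper bound is PSPACE for the stutter-free fragments and EXPSPACE otherwise. On hierarchical Markov chains (HMCs), the stutter-free fragments are left between #P and PSPACE.

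What is the true complexity of these problems? The obstacle is already present for termination. Etessami and Yannakakis [EY09, EY12] reduce it, and model checking generally, to the existential theory of the reals. They also show it hard for PosSLP, the problem of deciding whether an arithmetic circuit computes a positive integer. A matching upper bound is known for single-exit RMCs [ESY12]. The general bounds for Newton's method are exponential [SEY13], and the polynomial bound for the product of a stochastic grammar with an automaton needs a hypothesis on the grammar [ESY13].

Two recent preprints place the existential theory of the reals in the counting hierarchy [Mei26, OAI26]. This lowers the bounds obtained through that theory to the counting hierarchy or its exponential analogue, but does not make them tight. We avoid that theory as the means of solving the product with the specification, and obtain the following.

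**Theorem 1.1.** *Consider the problem of deciding whether an RMC satisfies a specification with probability greater than a given rational.*

1. *For unambiguous Büchi automata, and for termination, it is polynomial-time Turing equivalent to PosSLP.*
2. *For UTL and for LTL it is $\mathrm{EXP}^{\mathrm{PosSLP}}$-complete. Hardness holds for a fixed single-exit RMC.*

The probabilities are generally irrational, so computing them means computing them to a prescribed error $2^{-k}$.

**Theorem 1.2.** *The probability of a formula can be computed within the following bounds.*

1. *TL and $\mathrm{FO}^2[<]$ on HMCs, with $k$ in unary: one evaluation of a #P function. The problem is #P-hard.*
2. *TL and $\mathrm{FO}^2[<]$ on RMCs, with $k$ in unary: polynomial time with a PosSLP oracle, followed by one evaluation of an oracle-free #P function. The problem is both #P-hard and PosSLP-hard.*
3. *UTL and LTL on RMCs, with $k$ in binary and relative error $2^{-k}$: exponential time. The problem is EXP-hard.*
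4. *$\mathrm{FO}^2$ and $\mathrm{FO}^2[\mathrm{LTL}]$ on RMCs, with $k$ in binary: one evaluation of a #EXP function. The problem is #EXP-hard.*

*In parts 1, 2 and 4 the error is additive.*

Both theorems rest on a modification of Newton's method that solves one scalar quadratic equation per step. We show that it converges superlinearly except near quadratically many critical scales of the error. This form of analysis is reminiscent of the work of Vavasis and Ye on linear programming [VY96]. We then show that, on the systems needed for Theorem 1.2, the iteration can be run without subtraction, and hence in floating point.

**Organization:** Section 2 fixes definitions. Section 3 gives the iteration and is independent of logic. Section 4 translates chains and formulas into convenient forms. Section 5 proves the upper bounds and then the lower bounds.

## 2. Logic, Automata and Complexity Classes

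We use the logics of [BLW13], interpreted at the first position of an $\omega$-word. LTL has next ($\bigcirc$), previous ($\ominus$), until, since, and the future and past diamonds. UTL omits until and since, and TL keeps only the two diamonds. $\mathrm{FO}^2$ has order and successor, and $\mathrm{FO}^2[<]$ has order only. $\mathrm{FO}^2[\mathrm{LTL}]$ extends $\mathrm{FO}^2$ by temporal operators applied to formulas with at most one free variable. TL translates linearly into $\mathrm{FO}^2[<]$. The alphabet $\Sigma$ is the set of labels occurring in the model.

**Automata.** Automata have generalised Büchi acceptance on transitions. An automaton is *unambiguous* if no word has two accepting runs. We delete states that lie on no accepting run. Then a finite word labels at most one path between two given states, and an infinite word has at most one accepting run from a given state. The usual counter construction reduces to one acceptance set and preserves unambiguity.

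**Complexity Classes.** PosSLP asks whether a circuit over $\{0,1,+,-,\times\}$ has positive value. In $\mathrm{EXP}^{\mathrm{PosSLP}}$ queries may be exponentially long. The classes #P and #EXP count the accepting paths of nondeterministic machines running in polynomial and exponential time. A counting function approximates a probability after division by a specified power of two.

A *real algorithm* performs $+,-,\times,/,\sqrt{\ }$ and comparisons exactly, at unit cost. On rational inputs a polynomial-time real algorithm can be simulated in polynomial time with a PosSLP oracle ([ABKM09], and [Mam14, Theorem III.2] for square roots). To compute a number to *$k$ significant bits* is to give a floating-point number, with exponent in binary, that has relative error at most $2^{-k}$.

**Definable Numbers.** All formulas over the ordered field of reals in this paper have a bounded number of quantifier blocks. Such a formula of length $m$ can be made quantifier-free in time $2^{\mathrm{poly}(m)}$, with degrees and coefficient lengths $2^{\mathrm{poly}(m)}$ [BPR06, Chapter 14]. Call a number *$m$-definable* if it is the unique solution of a formula of length at most $m$. Cauchy's root bound gives the following.

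**Lemma 2.1.** *A nonzero $m$-definable number has absolute value between $2^{-2^{\mathrm{poly}(m)}}$ and $2^{2^{\mathrm{poly}(m)}}$. A formula of length $m$ that holds for all sufficiently small $\delta>0$ holds whenever $0<\delta\le2^{-2^{\mathrm{poly}(m)}}$.*

Least solutions of polynomial systems, and outputs of polynomial-time real algorithms on definable inputs, are definable with polynomial overhead.

**M-matrices.** Inequalities between vectors or matrices are entrywise. By an *M-matrix* we mean $M=I-N$ with $N\ge0$ and spectral radius $\rho(N)<1$. Its principal submatrices $M_S$ are M-matrices and have nonnegative inverses. We use three standard facts.

- **(M1)** If $f\le g$ outside $S$ and $Mf\le Mg$ on $S$, then $f\le g$.
- **(M2)** The determinant $\det M$ is positive and nonincreasing in $N$. Moreover
$$(M^{-1})_{ij}=\sum_\pi N(\pi)\,\frac{\det M_{\bar\pi}}{\det M}.$$
Here $\pi$ ranges over simple paths from $i$ to $j$, $N(\pi)$ is the product of the entries along $\pi$, and $\bar\pi$ is the set of indices not on $\pi$.
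- **(M3)** Given the off-diagonal entries of $N$, a vector $u>0$, and the vector $Mu\ge0$, any $M_S^{-1}$ can be computed with cubically many operations $+,\times,/$ on nonnegative numbers [GTH85, AXY02].

## 3. Monotone systems of equations

A *monotone system* in $n$ variables is $x=F(x)$, where
$$F(x)=F(0)+Lx+B(x,x),$$
all coefficients are nonnegative, and $B$ is symmetric and bilinear. Higher degrees reduce to this form through auxiliary variables. The Jacobian is $J(x)=L+2B(x,\cdot)$. We assume that a nonnegative solution exists and write $q$ for the least one. Variables with $q_j=0$ can be found in polynomial time [EY09], and we delete them.

**Theorem 3.1.** *Suppose that $\rho(J(q))<1$, and let $u>0$ satisfy $J(q)u\le u$. Let $\kappa$ be the ratio of the largest to the smallest of the numbers $u_j/q_j$, and let $0<\varepsilon\le1/4$. The iteration below reaches a point $x$ with $(1-\varepsilon)q\le x\le q$ within*
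$$O\big(n^2\log(n\log(\kappa/\varepsilon))\big)$$
*rounds. Each round takes $O(n^4)$ operations.*

We keep these hypotheses until the theorem is proved. The iteration does not need to know $u$.

### 3.1. The iteration

Call $x$ *admissible* if $0\le x\le q$ and $x\le F(x)$. For such $x$ put
$$r=F(x)-x,\qquad M=I-J(x),\qquad G=M^{-1},\qquad d=Gr .$$
Given an index $i$, let $c$ be column $i$ of $G$ and put $\ell(a)=(Ga)_i/c_i$. Let $G'$ be the inverse of $M$ with row and column $i$ removed, padded with zeros. Then
$$Ga=\ell(a)\,c+G'a, \tag{1}$$
because $Ga-\ell(a)c$ vanishes at $i$ and its image under $M$ agrees with $a$ elsewhere.

Each step moves from $x$ to a point $y$ through an intermediate point $z$.

- **Step 0** is Newton's step: $y=z=x+d$.
- **Step $i$**, for $1\le i\le n$, finds the least nonnegative solution $t$ of the quadratic equation
$$t=\ell\big(B(d+tc,\,d+tc)\big) \tag{2}$$
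and sets $z=x+d+tc$ and $y=x+d+G\,B(z-x,z-x)$.

A *round* performs steps $1,\dots,n$ in succession and then step 0. The iteration starts at $x=0$.

**Lemma 3.2.** *Every step is defined, $y$ is admissible, $x+d\le z\le y$, and*
$$z\ge F(x)+J(x)(z-x). \tag{3}$$
*For step $i\ge1$ we also have $y_i=z_i$ and*
$$y\ge F(x)+J(x)(y-x)+B(z-x,z-x). \tag{4}$$
*Finally, if $q-x\le\lambda u$ then $q-y\le\lambda u/2$.*

*Proof.* Put $e=q-x$. Expanding $F(q)=q$ at $x$ gives $e=d+GB(e,e)$. For step 0 this shows $y\le q$, and $F(y)-y=B(d,d)\ge0$.

For step $i$, put $\bar t=\ell(B(e,e))$. By (1), $d+\bar tc\le e$. So the right side of (2) is nonnegative at $0$ and at most $\bar t$ at $\bar t$. Hence $t$ exists and $t\le\bar t$, which gives $z\le q$ and then $y\le q$.

By (1) and (2), $y-z=G'B(z-x,z-x)$. This is nonnegative and vanishes at $i$. Inequalities (3) and (4) follow from $M(z-x)\ge r$ and $M(y-x)=r+B(z-x,z-x)$. Also
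$$F(y)-y=B(y-x,y-x)-B(z-x,z-x)\ge0 .$$

The last claim is the cone-vector estimate of [EKL10]:
$$q-y\le GB(e,e)\le\lambda GB(e,u)=\tfrac\lambda2\,G\,(J(q)-J(x))u\le\tfrac\lambda2\,GMu=\tfrac\lambda2u.\qquad\square$$

### 3.2. Few critical scales

**Lemma 3.3.** *There is a set $\Lambda$ of at most $n(n+1)$ positive numbers with the following property. Let $0<\theta\le1/(4n^2)$, and suppose that the interval $(\theta\lambda,\lambda/\theta)$ avoids $\Lambda$. Then a round that starts with $q-x\le\lambda u$ ends with $q-x\le4n\sqrt\theta\,\lambda u$.*

*Proof.* The steps commute with positive rescaling of the variables, so assume $q=\mathbf1$.

**The set $\Lambda$.** Consider the at most $n$ sets of the form $W=\{j:u_j\le u_l\}$. Let $F^W$ consist of the equations indexed by $W$, with every monomial that contains a variable outside $W$ deleted. Let $J^W$ be its Jacobian. For $0\le\lambda\le1/u_l$ and $S\subseteq W$, put
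$$H(\lambda)=I-J^W(\mathbf1-\lambda u),\qquad h_S(\lambda)=\frac{\det H(\lambda)_S}{\det H(0)_S}-1 .$$
Each $H(\lambda)$ is an M-matrix. The polynomial $h_S$ has degree at most $n$, vanishes at $0$, and is nondecreasing on this range by (M2). The Markov brothers' inequality for the derivative of a polynomial therefore gives
$$h_S(\lambda')\le n^2\,\frac{\lambda'}{\lambda}\,h_S(\lambda)\qquad(0<\lambda'\le\lambda\le1/u_l). \tag{5}$$
Let $\mu_S$ be the largest $\lambda\le1/u_l$ with $h_S(\lambda)\le1$, and let $\mu_{W,m}=\max_{|S|=m}\mu_S$. Take $\Lambda$ to be the set of all $\mu_{W,m}$. It contains every $1/u_l$, as the case $m=0$.

**Removing the large coordinates.** Fix $\lambda$ and $\theta$, and put $\eta=n^2\theta\le1/4$. Each $\lambda u_j$ is either at most $\theta$ or at least $1/\theta$. In the second case the error in coordinate $j$ is at most $1\le\theta\lambda u_j$, so there is nothing to prove. Let $W$ be the set of the other coordinates, and assume it is nonempty.

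Choose the largest $m$ with $\mu_{W,m}\ge\lambda/\theta$, and a set $S$ attaining $\mu_{W,m}$. Put $R=W\setminus S$. For $i\in R$ we have $\mu_{S\cup\{i\}}\le\theta\lambda$, so $h_{S\cup\{i\}}$ equals $1$ at that point. By (5),
$$h_S(\lambda)\le\eta,\qquad h_{S\cup\{i\}}(\lambda)\ge1/\eta\quad(i\in R). \tag{6}$$

From now on all vectors are restricted to $W$, the letters $F,J,B$ refer to $F^W$, and we write $u$ for $\lambda u$. Put
$$s=\mathbf1-F(\mathbf1),\qquad A=I-J(\mathbf1),\qquad H=I-J(\mathbf1-u)=A+2B(u,\cdot).$$
The entry $s_j$ is the total coefficient deleted from row $j$. Every deleted monomial contains a variable whose $u$-value is at least $1/\theta$. The hypothesis $J(q)u\le u$ for the original system thus yields
$$0\le s\le\theta Au .$$

Inequalities (3) and (4) remain true after the deletion, since every monomial contributes nonnegatively to their right sides. For any step of the round put $f=\mathbf1-z$ and $f'=\mathbf1-y$, so that $0\le f'\le f\le\mathbf1-x\le u$. The right sides of (3) and (4) equal
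$$F(z)-B(z-x,z-x)\qquad\text{and}\qquad F(y)-B(y-z,y+z-2x).$$
They can only decrease when $x$ is replaced by $\mathbf1-u$. Making this replacement and expanding at $\mathbf1$ gives
$$Hf\le s+B(u,u), \tag{7}$$
$$Hf'\le s+\psi(f),\qquad\text{where }\psi(f)=2B(u,f)-B(f,f). \tag{8}$$
Here (7) holds for every step and (8) for steps $i\ge1$.

**The equations in $S$ are nearly linear.** Let $b=H_S^{-1}B(u,u)_S$, extended by zero. We claim that
$$b\le\eta u. \tag{9}$$
Since $u\le\theta\mathbf1$, we have $J(\mathbf1-u)\ge(1-\theta)J(\mathbf1)$. Principal minors of $H$ are at least those of $A$. So (M2) and (6) give
$$H_S^{-1}\ge\frac{(1-\theta)^{n-1}}{1+\eta}\,A_S^{-1}.$$
We also have $A_Su_S=(Au)_S+J(\mathbf1)_{SR}\,u_R\ge0$ and
$$H_Su_S=(Au)_S+2B(u,u)_S+J(\mathbf1-u)_{SR}\,u_R\ge2B(u,u)_S+(1-\theta)A_Su_S .$$
Applying $H_S^{-1}$ gives $2b\le\big(1-(1-\theta)^n/(1+\eta)\big)u\le2\eta u$, which proves (9).

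**Step $i$ improves coordinate $i\in R$.** Put $U=S\cup\{i\}$, $p_0=\det A_U/\det A_S$ and $p=\det H_U/\det H_S$. By (6), $p_0\le\eta p$.

Let $v$ be column $i$ of $A_U^{-1}$ and $w^\top$ be row $i$ of $H_U^{-1}$, scaled so that $v_i=w_i=1$ and extended by zero. Then $Av$ and $w^\top H$ vanish on $S$, and their $i$th entries are $p_0$ and $p$. Write $\langle f,g\rangle=w^\top B(f,g)$. Comparing $w^\top Hv$ with $w^\top Av$ gives
$$2\langle u,v\rangle=p-p_0. \tag{10}$$

Let $u'=u-u_iv$. It vanishes at $i$ and equals $u$ outside $U$, and $Au'=Au$ on $S$. Hence $u'\ge0$ by (M1). Since $w^\top H\le0$ outside $U$,
$$0\ge w^\top Hu'=w^\top Au-p_0u_i+2\langle u,u'\rangle. \tag{11}$$
Thus $2\langle u,u'\rangle\le p_0u_i$. Together with (10), $u=u_iv+u'$ and $u_iv\le u$, this gives
$$2\langle u,u\rangle\le pu_i,\qquad 2u_i^2\langle v,v\rangle\ge(p-2p_0)u_i\ge pu_i/2. \tag{12}$$

Now consider step $i$, and let $\tau=f_i=f'_i$. We have $f\le\tau v+u'+b$ by (M1). Indeed, this is clear outside $S$, while on $S$ inequality (7) gives
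$$H(\tau v+u'+b)\ge Au+B(u,u)\ge Hf .$$
The map $\psi(f)=B(u,u)-B(u-f,u-f)$ is monotone on $[0,u]$, and $\tau v\le u$. Passing from $f$ to $\max(f,\tau v)$, we obtain
$$\psi(f)\le2B(u,\tau v+u'+b)-\tau^2B(v,v).$$

Since $f'\le u$, we have $w^\top Hf'\ge p\tau+w^\top Hu'$. Multiplying (8) by $w^\top$ and using (9), (10) and (11) therefore gives
$$p\tau+w^\top Au-p_0u_i+2\langle u,u'\rangle\le w^\top s+(p-p_0)\tau+2\langle u,u'\rangle+2\eta\langle u,u\rangle-\tau^2\langle v,v\rangle .$$
As $s\le Au$, it follows that
$$\tau^2\langle v,v\rangle\le p_0u_i+2\eta\langle u,u\rangle\le2\eta pu_i .$$
By (12), $\tau^2\le8\eta u_i^2$, so $\tau\le3\sqrt\eta\,u_i$.

**The final step.** Errors never increase, so the error $f$ after step 0 is at most $3\sqrt\eta\,u$ on $R$. On $S$ we have $H(3\sqrt\eta\,u+b)\ge s+B(u,u)\ge Hf$. By (M1) and (9),
$$f\le3\sqrt\eta\,u+b\le4\sqrt\eta\,u=4n\sqrt\theta\,u.\qquad\square$$

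*Proof of Theorem 3.1.* We maintain a bound $q-x\le\lambda u$. It holds initially for $\lambda_0=\max_jq_j/u_j$, and we must reach $\lambda_1=\varepsilon\lambda_0/\kappa$. Add both numbers to $\Lambda$, and let $D$ be the distance from $\log_2\lambda$ to $\log_2\Lambda$.

By Lemma 3.2, a round always lets us decrease $\log_2\lambda$ by $1$. If $D\ge4\log_2(4n)$, then Lemma 3.3 with $\theta=2^{-D}$ lets us decrease it by $D/4$. Between consecutive points of $\log_2\Lambda$, we thus spend $O(\log 2n)$ rounds near each end. In the remaining rounds $D$ grows by a factor $5/4$ until the midpoint is passed, and then shrinks by a factor $3/4$. There are $O(n^2)$ intervals, each of length at most $\log_2(\kappa/\varepsilon)$. $\square$

### 3.3. Exact computation

We now remove the hypothesis on the spectral radius.

**Corollary 3.4.** *Let a monotone system have coefficients given by arithmetic circuits, and let $q$ be its least solution. A polynomial-time real algorithm without square roots that receives $q$ as exact input can be simulated in polynomial time with a PosSLP oracle.*

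*Proof.* Let $m$ be the input size. For $0<\delta<1$ let $q_\delta$ be the least solution of $x=(1-\delta)F(x)$. Then $0<q_\delta\le q$. Also $q_\delta\to q$ as $\delta\to0$, because each iterate from $0$ is continuous in $\delta$. Moreover
$$q-q_\delta\ge J(q_\delta)(q-q_\delta)+\delta F(q_\delta),$$
so $\rho(J(q_\delta))<1$. Theorem 3.1 thus applies to the perturbed system with $u=(I-J(q_\delta))^{-1}\mathbf1$.

Given $h$, Lemma 2.1 supplies $\delta=2^{-2^{\mathrm{poly}(m,h)}}$ with $\|q-q_\delta\|_\infty\le2^{-2^h}$. It also bounds the resulting $\kappa$ by $2^{2^{\mathrm{poly}(m,h)}}$. So $\mathrm{poly}(m,h)$ operations approximate $q$ from below to within $2^{1-2^h}$.

After clearing denominators, each test in the given algorithm asks for the sign of $g(q)$, where the polynomial $g$ has a circuit of polynomial size. By Lemma 2.1, $g(q)$ is zero or has absolute value at least $2^{-2^{\mathrm{poly}(m)}}$. The gradient of $g$ on $[0,q]$ is bounded by $2^{2^{\mathrm{poly}(m)}}$. Hence polynomial $h$ suffices to determine the sign, including the case zero. $\square$

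### 3.4. Computation without subtraction

Subtraction-free forms of the ordinary Newton step are known for special systems, for example in [NP25]. The new point below is that the discriminant of (2) can also be found without cancellation.

**Proposition 3.5.** *Suppose that $s=\mathbf1-F(\mathbf1)\ge0$ and that $A=I-J(\mathbf1)$ is an M-matrix. Given the coefficients of $F$, the vector $s$, a vector $u>0$, and the vector $Au\ge0$, each step can be performed with $O(n^3)$ operations $+,\times,/,\sqrt{\ }$ on nonnegative numbers, maintaining $x$, $\mathbf1-x$ and $r$.*

*Proof.* Note that $q\le\mathbf1$. Put $e=\mathbf1-x$ and $C=2B(e,\cdot)$, so that $M=A+C$. Since $Mu=Au+Cu$, fact (M3) provides $G$ and $G'$. It also provides $A^{-1}$ and the matrix $A'$ obtained from $A$ as $G'$ is from $M$.

Expanding $F(\mathbf1)$ at $x$ gives $e=d+G(s+B(e,e))$. So after step 0 the complement is $G(s+B(e,e))$ and the residual is $B(d,d)$.

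For step $i$, put $\bar t=\ell(s+B(e,e))$ and $g=G'(s+B(e,e))$. Then $e=d+\bar tc+g$. Let $Q(t)=t-\ell(B(d+tc,d+tc))$, and write $Q(\bar t-\sigma)=\alpha-\beta\sigma-\gamma\sigma^2$. Using $\ell(Mc)=1$, we find
$$\alpha=\ell\big(s+B(g,\,e+d+\bar tc)\big),\qquad\beta=\ell(Ac)+2\ell(B(g,c)),\qquad\gamma=\ell(B(c,c)).$$

Only $\ell(Ac)$ still involves subtraction. Put $h=A'Cc$. The vector $A(c+h)$ vanishes outside $i$, and $(c+h)_i=c_i$, so its $i$th entry is $c_i/(A^{-1})_{ii}$. Also $\ell(Mh)=h_i/c_i=0$. Therefore
$$\ell(Ac)=c_i/(A^{-1})_{ii}+\ell(Ch)>0 .$$

Thus $Q$ is increasing up to $\bar t$, and $Q(0)\le0\le Q(\bar t)$. With $D=\sqrt{\beta^2+4\alpha\gamma}$, the required root $t$ and $\sigma=\bar t-t$ are
$$t=\frac{2\ell(B(d,d))}{\beta+2\gamma\bar t+D},\qquad\sigma=\frac{2\alpha}{\beta+D}.$$
Put $a=d+tc$ and $a'=G'B(a,a)$. Then
$$y=x+a+a',\qquad\mathbf1-y=G\big(s+B(\sigma c+g,\,e+a)\big),\qquad F(y)-y=B(a',2a+a').\qquad\square$$

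## 4. Translations

### 4.1. Translation I: From recursive Markov chains to grammars

We use a routine reformulation of the box notation for RMCs. There is a finite set of labelled vertices and a finite set of exits. A vertex emits its label and then chooses, with rational probabilities, among actions of three kinds:

- go to a vertex $v'$;
- return through an exit $\xi$;
- call $v'$ and, if the call returns through $\zeta$, continue at a specified vertex $\mathrm{ret}(\zeta)$.

In an HMC the vertices have levels. Calls enter a lower level, while moves and continuations preserve the level. We assume that the initial vertex never returns, padding finite trajectories if necessary.

The probabilities $q_{v\xi}$ of returning from $v$ through $\xi$ are the least solution of a monotone system [EY09]. In the equation for $x_{v\xi}$, a move of probability $p$ contributes $p\,x_{v'\xi}$, a return through $\xi$ contributes $p$, and a call contributes $p\sum_\zeta x_{v'\zeta}\,x_{\mathrm{ret}(\zeta)\xi}$. Put $\nu_v=1-\sum_\xi q_{v\xi}$.

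A *grammar* has *finite symbols* with probabilistic rules $X\to a$, $X\to aY$ or $X\to aYZ$, whose derivations terminate almost surely. It also has *infinite symbols* with rules $N\to aN'$ or $N\to aYN'$, and an initial distribution on these. So the infinite symbols form a Markov chain, each step of which emits a finite *block* of letters.

The grammar is *subcritical* if the expected length $u_X$ of the word derived from each finite symbol is finite. Its *data* are the rule probabilities, the initial probabilities and the $u_X$. If $J_{XY}$ is the expected number of occurrences of $Y$ in a rule for $X$, then $(I-J)u=\mathbf1$, so $I-J$ is an M-matrix.

Conditioning on the outcome of each call turns an RMC $\mathcal M$ into a grammar $\mathcal G$ with the same distribution on words. This combines the summary chain of [EY12] with the transformation of [BKKV]. There are symbols $X_{v\xi}$ of weight $q_{v\xi}$ and $N_v$ of weight $\nu_v$, and those of weight zero are omitted. If $v$ has label $a$, then its actions give the following rules.

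| Action | Rules |
|---|---|
| return through $\xi$ | $X_{v\xi}\to a$ |
| go to $v'$ | $X_{v\xi}\to aX_{v'\xi}$, $\;N_v\to aN_{v'}$ |
| call $v'$ | $X_{v\xi}\to aX_{v'\zeta}X_{\mathrm{ret}(\zeta)\xi}$, $\;N_v\to aX_{v'\zeta}N_{\mathrm{ret}(\zeta)}$, $\;N_v\to aN_{v'}$ |

The probability of a rule is that of the action, times the weights on the right, divided by the weight on the left.

For $0<\delta<1$ define $\mathcal G_\delta$ by changing only the probabilities of the rules of finite symbols. In these, multiply each action probability by $1-\delta$ and use the weights $q_\delta$. The mean matrix is then similar to $(1-\delta)J(q_\delta)$, so $\mathcal G_\delta$ is subcritical by the proof of Corollary 3.4.

**Lemma 4.1.** *Let $\delta=2^{-2^K}$. The following can be computed to $k$ significant bits.*

1. *The data of $\mathcal G_\delta$, in time $\mathrm{poly}(|\mathcal M|,K,k)$ with a PosSLP oracle.*
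2. *The same data, in time $2^{\mathrm{poly}(|\mathcal M|)}\mathrm{poly}(K,k)$ without an oracle.*
3. *For an HMC, the data of $\mathcal G$, which is subcritical, in time $\mathrm{poly}(|\mathcal M|,k)$.*

*Proof.* For parts 1 and 2, test which $\nu_v$ vanish, and find the exponent and mantissa of each datum by binary search. Lemma 2.1 bounds the range of the exponent. In part 1 the comparisons are provided by Corollary 3.4.

For part 2, the statement that a datum is at least $y$ has length $\mathrm{poly}(|\mathcal M|)$ when $\delta$ and $y$ are free variables. Eliminate its quantifiers. Each comparison then requires the signs of sums of $2^{\mathrm{poly}(|\mathcal M|)}$ floating-point numbers. The sign of such a sum is computable in time polynomial in its description: sort the terms by exponent, and shorten every gap too long for the lower terms to cancel a nonzero sum of the higher ones.

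For part 3, proceed upwards through the levels. Replace each call by transitions to the vertices $\mathrm{ret}(\zeta)$ with weights $q_{v'\zeta}$ and to a sink with weight $\nu_{v'}$. Merge vertices that cannot return into the sink. The level becomes an absorbing Markov chain, and (M3) gives its values $q$ and $\nu$ without subtraction.

A rule of a finite symbol contains at most one symbol of the same level. So the corresponding block of $J$ is transient and substochastic, and its row deficits are sums of rule probabilities. Hence $u$ is finite and (M3) gives it too.

This is a polynomial-size circuit over $+,\times,/$. Each gate at most doubles the error measured as $|\log(\text{computed}/\text{true})|$, and lengthens exponents by $O(1)$ bits. Polynomially many bits therefore suffice. $\square$

### 4.2. Translation II: From $\mathrm{FO}^2[<]$ to monomials

A *finite monomial* is an expression $\Gamma_0^*a_1\Gamma_1^*\cdots a_m\Gamma_m^*$ with $\Gamma_j\subseteq\Sigma$. In an *infinite monomial* the last factor is instead $\Gamma_m^\omega$ or $\Gamma_m^\infty$. The latter denotes the words over $\Gamma_m$ that contain each of its letters infinitely often. A monomial is *unambiguous* if no word has two factorisations along it.

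Mark the first occurrence of each letter in an infinite word, and its last occurrence if there is one. The *profile* of the word is the sequence $a_1,\dots,a_m$ of marked letters, each flagged as first, last or both. Let $\Gamma_j$ contain the letters that have been flagged first, but not last, among $a_1,\dots,a_j$. The words with this profile form the unambiguous monomial
$$a_1\Gamma_1^*a_2\cdots a_m\Gamma_m^\infty. \tag{13}$$
The mark or factor in which a position lies determines the sets of letters occurring strictly before and strictly after it.

The next lemma is a form of [BLW13, Theorem 4.6].

**Lemma 4.2.** *The language of an $\mathrm{FO}^2[<]$ formula $\varphi$ is a disjoint union of unambiguous monomials. These have unique names of length $\mathrm{poly}(|\varphi|,|\Sigma|)$, which can be recognised and decoded in polynomial time.*

*Proof.* The *type* of a position consists of its letter and the truth values there of the subformulas with at most one free variable. Only $\mathrm{poly}(|\varphi|,|\Sigma|)$ types occur in any one word. This is a theorem of Weis [Wei11], extended to infinite words in [BLW13, Proposition 4.5].

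The type of a position is computable from its letter and the sets of types before and after it. Call a proposed type *consistent* if it agrees with this computation. By induction on subformulas, a labelling that is consistent everywhere is the true one.

The names are profiles over the alphabet of types, using at most the above number of types. Remove the inconsistent types from each factor of (13). Keep the profile only if all marks are consistent, the last factor is nonempty and loses nothing, and the first mark satisfies $\varphi$. Projecting to letters gives exactly the words whose true labelling has that profile. Their factorisations are unique because the true labelling is unique. $\square$

### 4.3. Translation III: From $\mathrm{FO}^2[\mathrm{LTL}]$ to cascades

Call an unambiguous automaton *simple* if it comes with representations, as disjoint unions of unambiguous monomials, of the finite words leading from any state to any state, and of the infinite words accepted from any state.

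A *cascade* is a sequence of simple automata in which each reads a letter-by-letter relabelling of the sequence of transitions in the accepting run of its predecessor. It accepts if all its members accept. The product of a cascade is an unambiguous automaton.

**Lemma 4.3.** *The language of an $\mathrm{FO}^2[\mathrm{LTL}]$ formula $\varphi$ is a disjoint union of languages of cascades, each consisting of $O(|\varphi|)$ automata of size $2^{O(|\varphi|)}$. The cascades have unique names of exponential length, which can be recognised and decoded in exponential time. For LTL one cascade suffices.*

*Proof.* Discard the predicates not in $\varphi$. We annotate the word with the truth values of the subformulas with at most one free variable, from the inside out. The alphabet always has size $2^{O(|\varphi|)}$, and Boolean connectives need only relabelling.

For $\alpha\,\mathcal U\,\beta$, let $\Gamma$ be the set of letters satisfying $\alpha\wedge\neg\beta$. Use states $0$ and $1$, both initial. Letters in $\Gamma$ preserve the state. A letter $a\notin\Gamma$ leads from state $\beta(a)$ to either state. Reject the runs that eventually loop in state $1$ on $\Gamma$. The source state of each transition of the unique accepting run is the required truth value.

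The words leading from $s$ to $t$ are those in $\Gamma^*a\Sigma^*$ with $a\notin\Gamma$ and $\beta(a)=s$, together with $\Gamma^*$ if $s=t$. The words accepted from $s$ are those in the corresponding $\Gamma^*a\Sigma^\omega$, together with $\Gamma^\omega$ if $s=0$. So the automaton is simple. With $\Gamma=\emptyset$, the target state gives $\bigcirc\beta$. Reversing the transitions, starting in $0$ and accepting all runs gives simple automata for since and previous.

For $\exists y\,\vartheta(x,y)$, first record $\ominus\mathrm{true}$, and $\bigcirc\alpha$ and $\ominus\alpha$ for the subformulas $\alpha$ already treated. The truth value at $x$ is now determined by the letter at $x$ and the sets of letters before and after $x$. For example, a witness $y>x+1$ is visible in the letter at $y-1>x$.

Choose a profile and use the automaton with states $0,\dots,m$ that follows (13). It is simple, and its transitions determine the truth value. Each word matches exactly one choice.

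A last automaton checks that the first letter records $\varphi$. The name of the cascade is its sequence of profiles. $\square$

## 5. Verifying probabilistic systems

### 5.1. Unambiguous automata

Baier et al. [BKKMW] found an error in the treatment of unambiguous automata in [BLW13, Lemma 7.1] and gave a correct algorithm for finite Markov chains. We use neither that lemma nor its extension to RMCs. We follow the spectral approach of [BKKMW], but normalise eigenvectors by a second moment instead of by cuts.

**Proposition 5.1.** *Let $\mathcal A$ be unambiguous. Its acceptance probability under $\mathcal G$ or $\mathcal G_\delta$ is computed by a polynomial-time real algorithm, without square roots, from the least solution of a monotone system of size polynomial in $|\mathcal M|$ and $|\mathcal A|$.*

*Proof.* Assume there is one acceptance set. Let $W(w)$ be the $0/1$ matrix counting the paths on a finite word $w$. Let $E_X$ be its expectation when $w$ is derived from $X$. The matrices $q_XE_X$ are the least solution of the termination equations read as matrix equations, with the equation for a vertex labelled $a$ multiplied on the left by $W(a)$. The same holds for $W\otimes W$, and with the factor $1-\delta$ for $\mathcal G_\delta$. We include all of these systems, together with those for $q$ and $q_\delta$.

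We can therefore compute the matrix
$$T_{(N,s),(N',t)}=\sum_{N\to aYN'}p\,(W(a)E_Y)_{st},$$
where $p$ is the probability of the rule and $E_Y=I$ if $Y$ is absent. We can also compute its analogue $T_2$ for $W\otimes W$. All entries of all powers of $T$ and $T_2$ are probabilities. Let $z_{N,s}$ be the probability that the word derived from $N$ is accepted from $s$. Unambiguity gives $z=Tz$.

Call a strongly connected component $D$ of $T$ *good* if $\rho(T_D)=1$ and some edge within $D$ is realised by a block along a path containing an accepting transition. Since $\rho(T_D)\le1$, the first condition says that $I-T_D$ is singular. The second is a context-free emptiness test.

Every run, observed at block boundaries, eventually stays in one component. If $\rho(T_D)<1$ then $T_D^j\to0$, so almost surely no run stays in $D$. Thus almost surely every accepting run ends in a good component.

Let $D$ be good and let $y>0$ satisfy $T_Dy=y$. Multiplying the rows of $z=Tz$ indexed by $D$ by a positive left Perron vector shows that $z$ vanishes on the successors of $D$ outside $D$, and hence on their descendants. It follows that $z_D=cy$ for some $c\ge0$.

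Extend $y$ by zero and fix $(N,s)\in D$. Let $w_1,w_2,\dots$ and $N_1,N_2,\dots$ be the blocks and symbols generated from $N$, and put
$$\Phi_j=\sum_tW(w_1\cdots w_j)_{st}\,y_{N_j,t}\le\|y\|_1 .$$

We first show $c>0$. Define a process on $D$ that moves from $(N',t)$ to $(N'',t')$, emitting $w$, with probability
$$\Pr(w,N''\mid N')\;W(w)_{tt'}\;y_{N'',t'}/y_{N',t}.$$
It is irreducible, so it almost surely traces an accepting run. The law of its first $j$ blocks and symbols has density $\Phi_j/y_{N,s}$ with respect to the original law. These densities are uniformly bounded, so the law of the whole sequence is at most a constant times the original law. Hence $z_{N,s}>0$.

Now $c\Phi_j$ is the conditional probability of acceptance given the first $j$ steps. By Lévy's zero-one law it converges almost surely to the indicator of acceptance. Thus $c^2\,\mathbb E[\Phi_j^2]\to cy_{N,s}$, and
$$c=y_{N,s}\big/\lim_j\mathbb E[\Phi_j^2].$$

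The expectation is the $(N,s,s)$ entry of $T_2^jy^{(2)}$, where $y^{(2)}_{N',t,t'}=y_{N',t}\,y_{N',t'}$. Since the powers of $T_2$ are bounded, their Cesàro means converge to the projection onto $\ker(I-T_2)$ along $\operatorname{im}(I-T_2)$. So linear algebra gives the limit, and with it $z_D$.

Finally, $z$ vanishes at states that cannot reach a good component. Let $O$ be the union of the good components and $R$ the set of other states that can reach $O$. Splitting accepting runs at their first entry into $O$ gives $z_R=\sum_jT_R^j\,T_{RO}\,z_O$. Since $z_O>0$, convergence forces $\rho(T_R)<1$. One matrix inversion now gives $z_R$. Sum over the initial states, weighted by the initial distribution. $\square$

Corollary 3.4 now gives the upper bound in Theorem 1.1(1). An LTL formula has an unambiguous automaton of exponential size by Lemma 4.3, so the upper bound in Theorem 1.1(2) follows.

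**Corollary 5.2.** *There is $K=\mathrm{poly}(|\mathcal M|,m,k)$ such that the following holds for $\delta=2^{-2^K}$ and every unambiguous automaton of size at most $m$. Its acceptance probability under $\mathcal G_\delta$ approximates that under $\mathcal M$ with relative error at most $2^{-k}$.*

*Proof.* As $\delta\to0$, the block distributions of $\mathcal G_\delta$ converge in total variation to those of $\mathcal G$, and they have the same supports. Take a deterministic Rabin automaton for the language. Its product with the chain of infinite symbols, recording the states visited in each block, is a finite Markov chain with a fixed graph and convergent transition probabilities. So the acceptance probability converges, and it is identically zero if its limit is zero.

The required inequality thus holds for all small $\delta$. By Proposition 5.1 it is expressed by a formula of length $\mathrm{poly}(|\mathcal M|,m,k)$. Apply Lemma 2.1. $\square$

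### 5.2. Subcritical grammars

A *positive program* is a circuit on nonnegative reals with gates $+,\times,/$ and *avoidance gates*. An avoidance gate is specified by the rules of a grammar and a set $\Gamma\subseteq\Sigma$, which count towards the size of the program. It receives the data of a subcritical grammar with these rules. For each finite symbol $X$ it returns both the probability $x^\Gamma_X$ of deriving a word in $\Gamma^*$ and its complement $1-x_X^\Gamma$.

Which of these outputs vanish can be read from the rules. So we can keep track of all zero values while building a program.

**Lemma 5.3.** *A positive program of size $m$ with $m$-definable inputs can be evaluated to $k$ significant bits in time $\mathrm{poly}(m,k)$, given $\mathrm{poly}(m,k)$ significant bits of its inputs.*

*Proof.* All exact intermediate values are $\mathrm{poly}(m)$-definable, so Lemma 2.1 bounds the nonzero ones.

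Consider an avoidance gate. Delete the rules that emit a letter outside $\Gamma$, the symbols with $x^\Gamma_X=0$, and the rules containing these symbols. The remaining rules form a monotone system with least solution $x^\Gamma$.

Proposition 3.5 applies to this system, with $u$ the vector of expected lengths. Indeed, $s_X$ is the total probability of the deleted rules for $X$. The entry $(Au)_X$ is $1$ plus the sum, over these rules, of the probability times the $u$-values on the right side. Theorem 3.1 applies with the same $u$, and $\kappa\le2^{2^{\mathrm{poly}(m)}}$. Hence, on exact inputs, a circuit of size $\mathrm{poly}(m,h)$ over $+,\times,/,\sqrt{\ }$ gives all nonzero outputs of the gate with relative error $2^{-2^h}$. We set the other outputs to zero.

Replace every avoidance gate in this way. The result has $m'=\mathrm{poly}(m,h)$ gates, each of which at most doubles logarithmic errors. So the replacements cause a total logarithmic error of at most $2^{O(m')-2^h}$. This is below $2^{-k-2}$ for some $h=O(\log(mk))$. Rounding errors and input errors are amplified by at most $2^{O(m')}$ as well, and exponents have polynomial length. $\square$

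**Lemma 5.4.** *Given a subcritical grammar and an unambiguous monomial $L$, a positive program of polynomial size computes the probability that a given symbol derives a word in $L$. For a finite monomial it also computes $\mathbb E[\,|w|\,\mathbf1_{w\in L}]$.*

*Proof.* Consider any automaton on states $0,\dots,m$ whose transitions never decrease the state. Let $\Gamma_i$ be the set of letters that loop at $i$. Let $E_X^{ij}$ be the expected number of paths from $i$ to $j$ on the word derived from $X$. Avoidance gates give $E^{ii}=x^{\Gamma_i}$ and its complement.

For $i<j$, expanding the first rule gives $E^{ij}=J^{ij}E^{ij}+b^{ij}$. Here $b^{ij}$ is a polynomial with nonnegative coefficients in the entries with smaller $j-i$. A rule $X\to aYZ$ with $a\in\Gamma_i$ and probability $p$ contributes $p\,x_Z^{\Gamma_j}$ to $J^{ij}_{XY}$ and $p\,x_Y^{\Gamma_i}$ to $J^{ij}_{XZ}$. A rule $X\to aY$ with $a\in\Gamma_i$ contributes $p$ to $J^{ij}_{XY}$. Other rules contribute nothing.

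Thus $J^{ij}\le J$, and the complements give $J-J^{ij}$ without subtraction. Since
$$(I-J^{ij})u=\mathbf1+(J-J^{ij})u,$$
fact (M3) gives $E^{ij}$.

The automaton that follows a finite monomial yields its probability. For the weighted length take two copies of it, allowing each transition also to pass from the first copy to the second. This multiplies the number of paths by $|w|$.

For an infinite monomial, let $z^i_N$ be the probability that $N$ derives a word in the part of $L$ beginning with $\Gamma_i$. Let $T^{ij}$ be the $(i,j)$ block of the matrix $T$, defined as in Proposition 5.1. The block $T^{ii}$ is substochastic. Its row deficits are sums of terms $p$ and $p(1-x_Y^{\Gamma_i})$.

Almost surely the chain of infinite symbols enters a bottom component, and every letter derivable there occurs infinitely often. So $z^m$ is the probability of reaching, under $T^{mm}$, a bottom component whose set of derivable letters is contained in $\Gamma_m$ (for $\Gamma_m^\omega$) or equal to it (for $\Gamma_m^\infty$). For $i<m$, unambiguity gives
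$$z^i=\sum_{l\ge0}(T^{ii})^l\sum_{j>i}T^{ij}z^j .$$

In each case restrict to the unknown entries that are positive. Convergence of the series shows that the restriction of $I-T^{ii}$ is an M-matrix. Its row sums are the original deficits plus the discarded entries, so (M3) applies. $\square$

The next lemma lets us treat one subformula at a time, as Courcoubetis and Yannakakis do for finite chains [CY95].

**Lemma 5.5.** *Let a subcritical grammar and a simple automaton with $m$ states be given. A positive program of polynomial size computes the acceptance probability. If this is positive, the program also computes the data of a subcritical grammar that generates the accepting run, conditioned on acceptance. The number of rules grows by a factor of at most $m^4$.*

*Proof.* Lemma 5.4 gives the probability $E_X^{st}$ that the word from $X$ leads from $s$ to $t$, the corresponding weighted length, and the acceptance probability $z_{N,s}$. Use symbols $(X,s,t)$ and $(N,s)$ whenever $E_X^{st}$ and $z_{N,s}$, respectively, are positive.

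A transition $(s,a,s')$, together with a rule $X\to aYZ$ or $N\to aYN'$ of probability $p$, gives the rules
$$(X,s,t)\to(s,a,s')\,(Y,s',s'')\,(Z,s'',t)\quad\text{with probability}\quad p\,E_Y^{s's''}E_Z^{s''t}/E_X^{st},$$
$$(N,s)\to(s,a,s')\,(Y,s',t)\,(N',t)\quad\text{with probability}\quad p\,E_Y^{s't}z_{N',t}/z_{N,s}.$$
Shorter rules are treated in the same way. For an initial state $s$, the initial probability of $(N,s)$ is proportional to that of $N$ times $z_{N,s}$.

The products telescope on every finite derivation tree and every finite sequence of blocks, so these rules give the conditional distribution. The expected length for $(X,s,t)$ is the weighted length divided by $E_X^{st}$, which is finite. $\square$

### 5.3. Hierarchical and recursive Markov chains

*Proof of the upper bounds in Theorem 1.2.* For parts 1 and 2, use the monomials of Lemma 4.2. Each has an unambiguous automaton of polynomial size. For an HMC work with $\mathcal G$. For an RMC work with $\mathcal G_\delta$, where Corollary 5.2 provides a single polynomial $K$ for all the monomials. Compute polynomially many significant bits of the data by Lemma 4.1. This is the only use of the oracle, and an HMC does not need it.

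By Lemmas 5.3 and 5.4, the probability of each monomial can now be approximated in polynomial time with relative error at most $2^{-k-1}$. Let $2^l$ bound the number of names, and round each approximation down to $a/2^{l+k+1}$ with $a$ an integer. A nondeterministic machine guesses a name and produces $a$ accepting paths. The monomials are disjoint, so its count, divided by $2^{l+k+1}$, has additive error at most $2^{-k}$.

For parts 3 and 4, use the cascades of Lemma 4.3. Their products have size $2^{\mathrm{poly}(|\varphi|)}$, so exponential $K$ suffices in Corollary 5.2. Lemma 4.1(2) gives exponentially many significant bits of the data of $\mathcal G_\delta$ in exponential time.

Apply Lemma 5.5 to the members of a cascade in turn, and multiply the conditional acceptance probabilities. All grammars have size $\mathrm{poly}(|\mathcal M|)\,2^{O(|\varphi|^2)}$. This is therefore one positive program of exponential size, and Lemma 5.3 evaluates it in exponential time. For LTL there is only one cascade, which proves part 3. For part 4, guess the cascade and count as above. $\square$

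### 5.4. Lower bounds

The lower bounds in Theorem 1.1(1) and Theorem 1.2(1), (2) and (4) come from earlier work.

- On a finite Markov chain, a TL formula can have probability $2^{-n}$ times the number of satisfying assignments of a given propositional formula in $n$ variables [BLW13, Proposition 7.15].
- An $\mathrm{FO}^2$ formula can state that a prefix of exponential length $l$ encodes an accepting computation of a nondeterministic exponential-time machine [EVW02; BLW13, Proposition 7.16]. Under the uniform chain its probability is $|\Sigma|^{-l}$ times the number of accepting computations.
- Approximating the termination probability of an RMC to within any fixed additive error below $1/2$ is PosSLP-hard [EY09]. Termination is expressed by a single diamond.

It remains to treat UTL. A circuit is *succinct* if its gates are numbered in topological order and a given Boolean circuit returns the operation and operands of each gate.

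**Lemma 5.6.** *It is $\mathrm{EXP}^{\mathrm{PosSLP}}$-hard to decide whether $\mathrm{val}(g^+)>\mathrm{val}(g^-)$ for two gates of a succinct circuit over $\{0,1,+,\times\}$.*

*Proof.* Arithmetise the computation tableau of the oracle machine. We may assume that queries have a fixed format, with selector bits for the operation and operands of each instruction. After each row insert a universal circuit that evaluates the query tape, selecting operands by sums of products. Follow it by a test gate $[v>0]$ that supplies the answer.

This gives a succinct circuit with $m$ gates, where $m$ is exponential. Its output is $0$ or $1$, and all its values are integers of absolute value at most $V=2^{2^m}$.

We replace each test by a scaled Newton iteration for the sign function, of the kind used in [BX08]. Suppose that $|\tilde v-v|\le1/4$, and put $z=(2\tilde v-1)/V^2$. Then $z>0$ exactly when $v>0$, and $2^{-2^{m+2}}\le|z|\le1$. For $0<c\le1$ the map
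$$z\longmapsto\frac{2cz}{z^2+c^2}$$
preserves signs and sends absolute values in $[c^2,1]$ into $[c,1]$.

Apply it with $c=2^{-2^j}$ for $j=m+1,\dots,0$, which gives $|z|\ge1/2$. Then apply it $3m$ times with $c=1$. Each of these applications replaces $1-|z|$ by at most its square. So $(1+z)/2$ is within $2^{-2^{3m}}$ of $[v>0]$.

An arithmetic gate multiplies errors below $1$ by at most $3V$, and $(3V)^m2^{-2^{3m}}\le1/4$. By induction, all errors in the new circuit are at most $1/4$. Hence the machine accepts exactly when the output exceeds $1/2$.

All divisors are positive. Remove the divisions by carrying numerators and positive denominators. Then remove the subtractions by writing each integer as a difference. Every replacement uses a regular gadget, so succinctness is preserved. $\square$

The following reduction uses the stack to repeat a record in reverse, as in the hardness proof for LTL on pushdown systems [BEM97]. In addition, it makes all correct trees equally likely.

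**Proposition 5.7.** *There is a fixed single-exit RMC for which deciding whether a UTL formula has probability greater than $1/2$ is $\mathrm{EXP}^{\mathrm{PosSLP}}$-hard, and deciding whether it has positive probability is EXP-hard.*

*Proof.* The chain emits $+$ or $-$ with equal probability, then a word derived from $X$, and then a padding letter forever. The rules, with their probabilities, are
$$X\to\mathtt o\ \ (3/4),\qquad X\to\langle\,Y\,\rangle\,X\ \ (1/4),\qquad Y\to0Y0\mid1Y1\mid[\,X\,]\ \ (1/3\text{ each}).$$
Derivations terminate almost surely and encode binary trees uniquely. A node with record $w\in\{0,1\}^*$ and subtrees $t_1,t_2$ is written $\langle\,w\,[\,t_1\,]\,w^{\mathrm{rev}}\rangle\,t_2$. So each subtree begins next to a copy of its parent's record.

Take a succinct circuit with a single gate $\mathit{one}$ for the constant $1$. Assign each gate a list of pairs:

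- $(g_1,g_2)$ for $g_1\times g_2$;
- $(g_1,\mathit{one})$ and $(g_2,\mathit{one})$ for $g_1+g_2$;
- $(\mathit{one},\mathit{one})$ for $\mathit{one}$;
- the empty list for $0$.

A *legal record* contains a gate $g$, a height $h\ge1$, an index into the list of $g$, and the pair at that index. It also contains the wire values of a Boolean circuit checking these fields. Legal records have a fixed polynomial length, legality is expressed by a short propositional formula, and the wire values are unique.

A $(g,0)$-tree is a leaf, and exists only for $g=\mathit{one}$. A $(g,h)$-tree has at its root a legal record for $g$ and $h$, with some pair $(g_1,g_2)$. Its subtrees are a $(g_1,h-1)$-tree and a $(g_2,h-1)$-tree. By induction, there are exactly $\mathrm{val}(g)$ such trees once $h$ is at least the depth of $g$.

Fix $h$ to be the number of gates. All $(g,h)$-trees have the same shape and record length. So they have the same probability $\pi>0$, independent of $g$.

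Being a $(g,h)$-tree is a condition on the root record, together with conditions on windows of polynomial length beginning at each $\langle$ and each $]$. These check the length and legality of a record and compare it with the start of the adjacent subtree. A polynomial-size formula $\varphi_g$ using only $\Box$ and $\bigcirc$ expresses them. It has probability $\pi\,\mathrm{val}(g)$, independently of the sign emitted. Consequently
$$\Pr\big((+\wedge\varphi_{g^+})\vee(-\wedge\neg\varphi_{g^-})\big)=\tfrac12+\tfrac\pi2\big(\mathrm{val}(g^+)-\mathrm{val}(g^-)\big).$$
Lemma 5.6 gives the first claim.

For the second, read a succinct monotone Boolean circuit as a circuit over $+$ and $\times$. Its value problem is EXP-hard, and $\varphi_g$ has positive probability exactly when $g$ is true. $\square$

An approximation with relative error at most $1/2$ decides positivity. This completes the proofs of Theorems 1.1 and 1.2.

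The table compares the bounds for computing the probability. The new bounds are in bold, and each is tight in the sense of Theorem 1.2.

| Model | Logic | [BLW13] | This paper |
|---|---|---|---|
| HMC | TL, $\mathrm{FO}^2[<]$ | PSPACE | **#P** |
| RMC | TL, $\mathrm{FO}^2[<]$ | PSPACE | **#P together with PosSLP** |
| RMC | UTL, LTL | EXPSPACE | **EXP** |
| RMC | $\mathrm{FO}^2$, $\mathrm{FO}^2[\mathrm{LTL}]$ | EXPSPACE | **#EXP** |

## 6. Conclusions and open problems

The arithmetic cost of recursion is exactly that of PosSLP, for any number of exits. For UTL and LTL this cost scales with the automaton when an exact comparison is required. For approximation it is paid only once, on the model, and the formula is then handled in floating point.

We have not classified exact threshold comparison for TL, $\mathrm{FO}^2[<]$, $\mathrm{FO}^2$ or $\mathrm{FO}^2[\mathrm{LTL}]$. Our algorithms for these logics, like those of [BLW13], add up at least exponentially many algebraic numbers. Approximating the summands does not decide whether their sum equals a given threshold, so the bounds of Theorem 1.2 are not claimed for that problem.

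## References

- [ABKM09] E. Allender, P. Bürgisser, J. Kjeldgaard-Pedersen, P. B. Miltersen. On the complexity of numerical analysis. *SIAM J. Comput.* 38, 2009.
- [AXY02] A. S. Alfa, J. Xue, Q. Ye. Accurate computation of the smallest eigenvalue of a diagonally dominant M-matrix. *Math. Comp.* 71, 2002.
- [BEM97] A. Bouajjani, J. Esparza, O. Maler. Reachability analysis of pushdown automata: application to model-checking. *CONCUR*, 1997.
- [BKKMW] C. Baier, S. Kiefer, J. Klein, D. Müller, J. Worrell. Markov chains and unambiguous automata. arXiv:1605.00950.
- [BKKV] T. Brázdil, S. Kiefer, A. Kučera, I. Hutařová Vařeková. Runtime analysis of probabilistic programs with unbounded recursion. arXiv:1007.1710.
- [BLW13] M. Benedikt, R. Lenhardt, J. Worrell. Two variable vs. linear temporal logic in model checking and games. *LMCS* 9(2:04), 2013.
- [BPR06] S. Basu, R. Pollack, M.-F. Roy. *Algorithms in Real Algebraic Geometry*, 2nd ed. Springer, 2006.
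- [BX08] R. Byers, H. Xu. A new scaling for Newton's iteration for the polar decomposition and its backward stability. *SIAM J. Matrix Anal. Appl.* 30, 2008.
- [CY95] C. Courcoubetis, M. Yannakakis. The complexity of probabilistic verification. *J. ACM* 42, 1995.
- [EKL10] J. Esparza, S. Kiefer, M. Luttenberger. Computing the least fixed point of positive polynomial systems. *SIAM J. Comput.* 39, 2010.
- [ESY12] K. Etessami, A. Stewart, M. Yannakakis. Polynomial time algorithms for multi-type branching processes and stochastic context-free grammars. arXiv:1201.2374.
- [ESY13] K. Etessami, A. Stewart, M. Yannakakis. Stochastic context-free grammars, regular languages, and Newton's method. arXiv:1302.6411.
- [EVW02] K. Etessami, M. Y. Vardi, T. Wilke. First-order logic with two variables and unary temporal logic. *Inform. and Comput.* 179, 2002.
- [EY09] K. Etessami, M. Yannakakis. Recursive Markov chains, stochastic grammars, and monotone systems of nonlinear equations. *J. ACM* 56, 2009.
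- [EY12] K. Etessami, M. Yannakakis. Model checking of recursive probabilistic systems. *ACM Trans. Comput. Log.* 13, 2012.
- [GTH85] W. K. Grassmann, M. I. Taksar, D. P. Heyman. Regenerative analysis and steady state distributions for Markov chains. *Oper. Res.* 33, 1985.
- [Mam14] M. Mamino. On the computing power of $+$, $-$, and $\times$. arXiv:1401.4879.
- [Mei26] A. Meiburg. $\exists\mathbb R\subseteq\mathsf{CH}$. arXiv:2610.10514.
- [NP25] M. Najafi Kalyani, F. Poloni. Accuracy and componentwise accuracy in multilinear PageRank. arXiv:2506.18356.
- [OAI26] OpenAI. Existential–universal real sentences in the counting hierarchy. Preprint, github.com/openai/math, 2026.
- [SEY13] A. Stewart, K. Etessami, M. Yannakakis. Upper bounds for Newton's method on monotone polynomial systems, and P-time model checking of probabilistic one-counter automata. arXiv:1302.3741.
- [VY96] S. A. Vavasis, Y. Ye. A primal-dual interior point method whose running time depends only on the constraint matrix. *Math. Program.* 74, 1996.
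- [Wei11] P. Weis. *Expressiveness and Succinctness of First-Order Logic on Finite Words*. PhD thesis, University of Massachusetts Amherst, 2011.
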